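\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal{CC}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Opp}{\operatorname{Opp}}
\newcommand{\ep}{\varepsilon}

\title{Coboundary expansion over all groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\ge2$ we construct bounded degree $d$-dimensional simplicial complexes that are coboundary expanders over all coefficient groups at once: over every group in degree one, and over every Abelian group in every degree below $d$. The expansion constant does not depend on the coefficients, and the complexes are $(d-1)$-connected. Earlier bounded degree constructions were tailored to the coefficients. Our complexes are obtained by gluing a fixed number of quotients of coset complexes.
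\end{abstract}

\section{Introduction}

Kaufman, Oppenheim and Weinberger \cite{KOW} proved that for every finite group $\Lambda$ there are bounded degree coset complexes with $1$-coboundary expansion over $\Lambda$. These are defined over $\F_p[t]/\langle t^s\rangle$ with $p>|\Lambda|$, so both the complexes and their degree depend on $\Lambda$. In this paper we construct one bounded degree family that works for every group, and for cochains of every degree.

\subsection{Our contribution}

We write $h^j(X,\Lambda)$ for the coboundary expansion constant of $X$ in degree $j$ with coefficients in $\Lambda$ (see Section \ref{sec:back}).

\begin{theorem}[Main Theorem]\label{main}
For every $d\ge2$ there are constants $D,\beta>0$ and finite pure $d$-dimensional simplicial complexes $X_k$, with $|X_k(0)|\to\infty$ and with every vertex in at most $D$ simplices, such that:
\begin{enumerate}
\item $h^0(X_k,\Lambda)\ge\beta$ and $h^1(X_k,\Lambda)\ge\beta$ for every group $\Lambda$, finite or infinite.
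\item $h^j(X_k,A)\ge\beta$ for every Abelian group $A$ and every $0\le j<d$.
\item $X_k$ is $(d-1)$-connected.
\end{enumerate}
\end{theorem}

This covers every degree and every coefficient group for which coboundary expansion is defined. It cannot be obtained by a better analysis of the complexes in \cite{KOW}. Indeed, in an infinite family of connected finite covers of one finite complex, every member has a non-trivial connected finite cover, namely a component of its fibre product with a larger member. Hence it has non-trivial first cohomology over some finite group.

We do not prove that the $X_k$ are local spectral expanders, which applications to agreement testing also require, and we do not estimate $D$ and $\beta$.

\subsection{Coefficients in earlier constructions}

\textbf{Cosystolic expansion.} Coboundary expansion originates in the works of Linial and Meshulam \cite{LM} and Gromov \cite{Gro}. Its relaxation, cosystolic expansion, allows cohomology and can be deduced from the links \cite{KKL,EK}. By the work of Dikstein and Dinur \cite{DD}, this deduction is uniform in the coefficients. The dependence on the coefficients therefore enters only through the vanishing of cohomology.

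\textbf{Degree one.} Chapman and Lubotzky \cite{CL} constructed bounded degree $1$-coboundary expanders over $\F_2$. This was extended to each fixed symmetric group in \cite{BLM,DDL}, and to groups without $p$-torsion in \cite{KOW}. The quantitative refinements for coset complexes in \cite{OS,DOV} keep the restriction on the coefficients.

\textbf{Higher degrees.} A recent preprint of OpenAI \cite{OAI} constructs bounded degree coboundary expanders over $\F_2$ in every dimension, using the cosystolic expanders of Oppenheim and Valentiner-Branth \cite{OVB}. These are again covers of a fixed complex.

\textbf{All groups.} Sparse $1$-coboundary expanders over all groups were known with unbounded degree \cite{DLW}; see also \cite{HR} for examples of sub-polynomial degree. Vigolo \cite{Vig} constructed expander graphs that become simply connected when their short cycles are filled, without a bound on coboundary expansion.

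\subsection{Comparison to similar results}

The closest works are \cite{KOW} and \cite{OAI}. As they do, we prove a cosystolic inequality and a vanishing theorem separately. Like \cite{KOW} we use presentations of Steinberg groups, and like \cite{OAI} we use the opposition complex in the twin building of $\SL_n(\F_p[t,t^{-1}])$.

Several other tools are borrowed. Our analysis of links adapts the cone method \cite{Gro,LMM,KO21,DD} to complexes close to those in \cite{OVB}, and the local-to-global step is a version of the arguments in \cite{EK,DD}. Rigidity of cocycles via property (T) is familiar from ergodic theory \cite{Fur}, and killing homology with scalars goes back to Quillen \cite{Qui}. What is new is the gluing, and the way in which it kills the fundamental group.

\subsection{Proof overview}

\paragraph*{Robust families.} We isolate a form of cosystolic expansion that is preserved when complexes of comparable size are glued along a subcomplex that also has it. After this, the problem is purely topological.

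\paragraph*{The pieces.} We show that affine and parabolic groups over $\F_p[t]$ give robust families. They act on $V_k=(\F_p[t]/\langle t^{k^2}\rangle)^{M+N}$, for fixed $M$ and $N$, and in low degrees the homology of the resulting covers does not depend on $k$.

\paragraph*{Killing the fundamental group.} We adjoin finitely many $\F_p$-linear operators on $\F_p[t]/\langle t^{k^2}\rangle$. One of them, $\ep$, has rank one, so the corresponding elementary matrix fixes a $1/p$ fraction of $V_k$. Filling these loops takes us out of the class of covering spaces, and it makes the translation by $t^{k^2}$ null-homotopic. We then glue two copies of the complex by a quadratic bijection of $V_k$, which converts this translation into an elementary matrix with entry $t^{k^2}$. Since $t^{k^2}$ and $\ep$ generate the unit ideal, the whole fundamental group collapses.

\paragraph*{Killing the higher homotopy groups.} The resulting complexes have highly connected maps to one finite simply connected complex. We pass to a bounded degree model of the homotopy fibre.

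\section{Background}\label{sec:back}

Throughout, $d\ge2$ is fixed, $N=3(d+2)^2$ and $M=N^2+N$. We fix a prime $p\equiv1\pmod N$ that is sufficiently large in terms of $d$, and $\zeta\in\F_p^\times$ of order $N$. For $k\ge2$ put
\[
\OO=\F_p[t],\qquad \OO_k=\OO/\langle t^{k^2}\rangle,\qquad V_k=\OO_k^{M+N},\qquad \nu_k=|V_k|.
\]
Implied constants never depend on $k$ or on the coefficient group. We write $[a,b]=aba^{-1}b^{-1}$.

\subsection{Coboundary and cosystolic expansion}

With Abelian coefficients we use the usual simplicial cochains and coboundary map $\delta$. For an arbitrary group $\Lambda$, a $1$-cochain is a function on oriented edges with $\phi(v,u)=\phi(u,v)^{-1}$, and $\delta\phi(u,v,w)=\phi(u,v)\phi(v,w)\phi(w,u)$. A \emph{gauge} is a function $\psi:X(0)\to\Lambda$. It acts by $\psi.\phi(u,v)=\psi(u)\phi(u,v)\psi(v)^{-1}$, and the $1$-coboundaries are the orbit of the trivial cochain. The $0$-coboundaries are the constants; in degree $0$ the group law plays no role.

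Let $|\phi|$ be the size of the support of $\phi$. If $X$ is pure, let $\|\phi\|$ be the probability that a uniformly random $j$-face of a uniformly random maximal simplex lies in the support of the $j$-cochain $\phi$. Then $h^j(X,\Lambda)$ is the largest $\beta$ such that every $j$-cochain $\phi$ is within distance $\|\delta\phi\|/\beta$ of a coboundary. Using cocycles instead of coboundaries defines $h^j_{\rm cosys}$. In a bounded degree family, $\|\phi\|\asymp|\phi|/|X(0)|$.

We call $X$ a \emph{$\lambda$-local spectral expander} if the weighted $1$-skeleta of $X$ and of its links of positive dimension have second eigenvalue at most $\lambda$. By trickling down \cite{Opp}, if $\dim X<n$, all these graphs are connected, and the $1$-dimensional links have second eigenvalue at most $\lambda<1/n$, then $X$ is a $\lambda/(1-n\lambda)$-local spectral expander.

\begin{theorem}[{\cite[Theorem 1.2]{DD}}]\label{DD}
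Let $X$ be a $\lambda$-local spectral expander of dimension at least $3$ and let $\Lambda$ be any group. If the vertex links have $h^1\ge\beta$ and the edge links have $h^0\ge\beta$ over $\Lambda$, then $h^1_{\rm cosys}(X,\Lambda)\ge\beta^2/24-e\lambda$.
\end{theorem}

\subsection{Coset complexes}

For a family $\mathcal K$ of subgroups of $G$, the \emph{coset complex} $\CC(G,\mathcal K)$ is the nerve of the left cosets of its members. The \emph{color} of a vertex is the member of which it is a coset. The complex is homotopy equivalent, naturally in $\mathcal K$, to the complex $\Delta(G,\mathcal K)$ of all finite subsets of $G$ that lie in one such coset \cite{AH}.

\begin{lemma}\label{enlarge}
Let $K\in\mathcal K$ and $K<K^+<G$. If $\CC(K^+,\{K'\cap K^+\}_{K'\in\mathcal K})$ is $d$-connected, then replacing $K$ by $K^+$ induces bijections on $\pi_j(\Delta(G,\mathcal K))$ for $j\le d$.
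\end{lemma}
\begin{proof}
Adding $K^+$ to the family cones off copies of this $d$-connected complex in the nerve. Removing $K$ afterwards does not change $\Delta$.
\end{proof}

\begin{theorem}[{\cite[Corollary 4.7, Theorem 1.2]{EJ}}]\label{EJ}
Let $G$ be generated by finite elementary Abelian $p$-groups $G_1,\dots,G_n$, any two of which generate a nilpotent group of class at most $2$. Then the graphs $\CC(\langle G_i,G_j\rangle,\{G_i,G_j\})$, $i\ne j$, have second eigenvalue at most $1/\sqrt p$. If $p>n^2$, then $G$ has property (T).
\end{theorem}

Let $e_0,\dots,e_{n-1}$ be the standard basis of $\OO^n$. Extend it to an $\F_p$-basis $(e_a)_{a\in\Z}$ of $\F_p[t^{\pm1}]^n$ by $e_{a+n}=te_a$. Let $U<\SL_n(\OO)$ be the finite index subgroup of all $g$ with $ge_a\in e_a+\operatorname{span}\{e_b:b>a\}$ for every $a$. Let $U_j<U$ be the stabilizer of $\operatorname{span}\{e_b:b<j\}$. It depends only on $j$ modulo $n$, and it is the unitriangular group over $\F_p$ in the basis $e_{j-n},\dots,e_{j-1}$.

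\begin{theorem}[Abramenko \cite{Abr}]\label{Abr}
If $p\ge2^n$, then $\CC(U,\{U_j\}_{0\le j<n})$ is $(n-3)$-connected.
\end{theorem}

This complex consists of the chambers opposite to a fixed chamber of the twin building. The theorem comes from the filtration of the contractible building used for \cite[Theorem A]{Abr}, whose attaching complexes are $(n-2)$-spherical by \cite[Theorem B]{Abr}. The identification and the filtration are also written out in \cite[Section 3]{OAI}.

\subsection{Steinberg groups}

For a ring $R$, the group $\St_M(R)$ has generators $x_{ij}(r)$, where $1\le i\ne j\le M$ and $r\in R$. They are additive in $r$, and satisfy $[x_{ij}(r),x_{jl}(r')]=x_{il}(rr')$ for $i\ne l$, and $[x_{ij}(r),x_{ab}(r')]=1$ for $j\ne a$, $i\ne b$. The group acts on $R^M$ by elementary matrices.

\begin{theorem}[Krsti\'c--McCool \cite{KM}]\label{KM}
If $R$ is a finitely presented ring and $M\ge4$, then $\St_M(R)$ is finitely presented.
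\end{theorem}

\begin{lemma}\label{affine}
Let $R$ be generated as a ring by a set $\Omega\ni1$, and let $\St_M(R)\to G$ be a homomorphism. Let $T_1,\dots,T_M\in G$ be commuting elements such that $[x_{ij}(1),T_j]=T_i$, and $T_j$ commutes with $x_{il}(r)$ for $l\ne j$ and $r\in\Omega$. Then the homomorphism extends to $R^M\rtimes\St_M(R)$, sending the $i$-th basis vector to $T_i$.
\end{lemma}
\begin{proof}
Taking commutators through a fourth index shows that $T_j$ commutes with $x_{il}(r)$ for all $r\in R$ and $l\ne j$. Put $T_i^j(r)=[x_{ij}(r),T_j]$; it commutes with $T_l$ for $l\ne j$. Write ${}^ab=aba^{-1}$. For distinct $i,j,l$, the identity $[ab,c]={}^a[b,c]\,[a,c]$ gives
\begin{equation}\label{hw}
{}^{x_{il}(r)}T_l^j(r')=[x_{ij}(rr')x_{lj}(r'),T_j]={}^{x_{ij}(rr')}T_l^j(r')\;T_i^j(rr').
\end{equation}
For $r'=1$ this says that $T_i^l(r)=T_i^j(r)$, so we may drop the upper index. By choosing that index suitably, we see that $T_i(r)$ commutes with every $T_b$ and with every $x_{ab}(r')$, $b\ne i$. Hence it commutes with every $T_a(r')$. The same commutator identity now shows that $T_i(r)$ is additive in $r$, and \eqref{hw} becomes $[x_{il}(r),T_l(r')]=T_i(rr')$. These relations define $R^M\rtimes\St_M(R)$.
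\end{proof}

\section{Robust families of complexes}

\begin{definition}
A bounded degree family $(Y_k)$ with $O(\nu_k)$ vertices is \emph{robust} if there is $\eta>0$ such that the following hold for all Abelian groups $A$ and all groups $\Lambda$.
\begin{itemize}
\item[\rm(S)] For $0\le j\le d$, every $A$-valued $j$-cocycle $\phi$ with $|\phi|\le\eta\nu_k$ is of the form $\delta\psi$ with $|\psi|=O(|\phi|)$. For $j=0$ this means that $\phi=0$.
\item[\rm(R)] Two $\Lambda$-valued $1$-cocycles that differ on $s\le\eta\nu_k$ edges are related by a gauge $\psi$ with $|\psi|=O(s)$.
\item[\rm(C)] Every $\Lambda$-valued $1$-cochain $\phi$ differs from a cocycle on $O(|\delta\phi|)$ edges.
\end{itemize}
\end{definition}

\begin{lemma}\label{glue}
If $(Y_k')$, $(Y_k'')$ and $(Y_k'\cap Y_k'')$ are robust, then so is $(Y_k'\cup Y_k'')$.
\end{lemma}
\begin{proof}
For (S), take small primitives $\psi',\psi''$ on the two parts. On the intersection their difference is a small cocycle, so it equals $\delta\chi$ with $\chi$ small. Extend $\chi$ by zero and add $\delta\chi$ to $\psi''$. The two primitives now agree.

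For (R), take small gauges $\psi',\psi''$ on the two parts. On the intersection $(\psi')^{-1}\psi''$ fixes a cocycle, so its support is a union of components. It is small, hence empty by (S) in degree $0$.

For (C), we may assume that $|\delta\phi|$ is a small multiple of $\nu_k$. Correct $\phi$ on each part. By (R), the two corrections are related on the intersection by a gauge with support $O(|\delta\phi|)$. Extend it by $1$, apply it on one part, and glue.
\end{proof}

We will use a homological form of (S). A \emph{test sequence} consists of indices $k_i$, Abelian groups $A_i$ and integers $s_i\ge1$ with $s_i/\nu_{k_i}\to0$. Its \emph{test complex} is the complex of sequences $\phi_i\in C^*(Y_{k_i},A_i)$ with $|\phi_i|=O(s_i)$, modulo the sequences that are eventually zero. Then (S) holds if and only if all test complexes are exact in degrees $0,\dots,d$. Indeed, if (S) fails, there are cocycles with $0<|\phi_i|\le\nu_{k_i}/i$ that have no primitive of size at most $i|\phi_i|$, and we take $s_i=|\phi_i|$. The converse is immediate.

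A \emph{model} of a group $G$ is a finite simplicial complex $BG$ with fundamental group $G$ and $d$-connected universal cover. One exists when $G$ has type $F_{d+1}$. An action of $G$ on finite sets $O_k$ is \emph{robust} if the corresponding covers of $BG$ are.

This does not depend on the model. The test complex is $C^*(BG,\mathcal M)$, where $\mathcal M$ is the $G$-module of sequences of functions $O_{k_i}\to A_i$ with support $O(s_i)$, modulo the eventually zero ones. So (S) says that $H^j(G,\mathcal M)=0$ for $j\le d$. For (R) and (C), contract a spanning tree of $BG$. Up to a gauge, a $1$-cochain becomes a choice, for each generator $g$ of a finite presentation, of a \emph{lift} $\hat g$: a permutation of $O_k\times\Lambda$ that covers $g$ and commutes with the right action of $\Lambda$. It is a cocycle when the lifts satisfy the relations. Changing the finite presentation changes the counts in (R) and (C) by bounded factors.

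\begin{lemma}\label{normal}
Let $\Sigma\triangleleft G$ be groups of type $F_{d+1}$, with $G$ acting on the sets $O_k$. If the action of $\Sigma$ is robust, then so is the action of $G$.
\end{lemma}
\begin{proof}
Property (S) follows from the Hochschild--Serre spectral sequence. The orbits of $\Sigma$ have size $\asymp\nu_k$. Hence a gauge with small support that commutes with a lifted action of $\Sigma$ is trivial.

For (R), apply a small gauge so that the two lifted actions agree on $\Sigma$. The two lifts of each generator of $G$ then differ by a small gauge that commutes with $\Sigma$, so they are equal.

For (C), we may assume that the number $s$ of violated relations is a small multiple of $\nu_k$. First correct the lifts to an action $\sigma\mapsto\hat\sigma$ of $\Sigma$. For each further generator $g$, the actions $\sigma\mapsto\hat g\hat\sigma\hat g^{-1}$ and $\sigma\mapsto\widehat{g\sigma g^{-1}}$ differ over $O(s)$ points on the generators of $\Sigma$. By (R) we can change $\hat g$ over $O(s)$ points to make them equal. Every relator of $G$ now evaluates to a small gauge that commutes with $\Sigma$, and so it is trivial.
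\end{proof}

\section{Coset complexes of parabolic groups}

\subsection{The links}

A \emph{line} is a directed path $v_0\to\dots\to v_l$, with $N-1\le l\le M+N$ and with edges of distinct colors, together with the following \emph{extra edges}. For one \emph{special} edge $v_{c-1}\to v_c$, we allow finitely many edges of the same color from new vertices into $v_c$, and from $v_{c-1}$ to new vertices.

The \emph{pattern group} $K$ of a line consists of the matrices over $\F_p$, indexed by its vertices, that have $1$ on the diagonal and whose entry $(b,a)$, $b\ne a$, is zero unless there is a path from $a$ to $b$. For a set $J$ of colors, let $K_J$ be the subgroup defined by the paths that avoid $J$. Put $Y_J=\CC(K_J,\{K_{J\cup\{i\}}\}_{i\notin J})$.

\begin{lemma}\label{links}
There is $\beta>0$, depending only on $d$, such that the following holds for all lines, provided $p$ is large in terms of $d$. If $|J|\le d+1$, then $Y_J$ is $d$-connected, $h^j(Y_J,A)\ge\beta$ for all Abelian $A$ and $j\le d$, and $h^1(Y_J,\Lambda)\ge\beta$ for all $\Lambda$.
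\end{lemma}
\begin{proof}
Say that a class of complexes has \emph{bounded fillings up to dimension $m$} if for each $s$ there is $s'=s'(s,d)$ with the following property. When $p\ge s'$, every simplicial map from a PL sphere of dimension at most $m$ with at most $s$ vertices is null-homotopic inside a subcomplex with at most $s'$ vertices. For the empty sphere this means that the complex is non-empty. There are finitely many such configurations, so the map then extends simplicially to a PL ball of bounded size.

\emph{Step 1: pushing spheres.} Let $Y'\subseteq Y$ be a full subcomplex. Suppose that for the simplices $\tau$ disjoint from $Y'$, the complexes $Y_\tau\cap Y'$ have bounded fillings up to dimension $m-1$. We recall the standard way to move a sphere of dimension at most $m$ into $Y'$. Take a simplex $\sigma$ of the sphere that is maximal among those with no vertex mapped to $Y'$. Its link is a sphere of lower dimension, mapped into some $Y_\tau\cap Y'$. Fill it there by a ball $B$, and replace $\sigma*\partial B$ by $\partial\sigma*B$. This removes $\sigma$ and creates no new simplex of this kind. So a bounded sphere is moved into $Y'$ by a bounded homotopy.

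\emph{Step 2: transversal subspaces.} Let $E$ be a finite dimensional $\F_p$-space with subspaces $F_1\supset\dots\supset F_r$, where $F_i$ has codimension $i$ and $r\le d+2$. Let $\Opp_r(E)$ be the order complex of the subspaces $S$ that are complementary to some $F_i$. We show by induction on $r$ that it has bounded fillings up to dimension $r-2$. The case $r=1$ is trivial.

The link of a subspace $S$ of dimension $r$ is $\Opp_{r-1}(S)$. By Step 1 we may therefore assume that all vertices $S$ of our sphere have $\dim S<r$. As $p$ is large, there is a one-dimensional subspace $S_0$ outside $F_1$ and outside the boundedly many hyperplanes $S+F_{\dim S+1}$. The inclusions $S\subset S+S_0\supset S_0$ contract the sphere.

\emph{Step 3: the complexes $Y_J$.} Deleting $J$ cuts the path into at most $d+2$ intervals, and one of them has at least $2(d+2)$ edges. Either its first $r=d+2$ edges or its last $r$ edges are not special. Reversing all edges corresponds to the isomorphism $g\mapsto(g^{-1})^{\mathsf T}$, so we may assume the former. Let $I$ be the colors of these edges and let $v_a$ be the first vertex of the interval.

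Let $J'\supseteq J$ be disjoint from $I$. The group $K_{J'}$ acts on the span $E$ of the vertices reachable from $v_a$ avoiding $J'$. Let $F_i$ be spanned by those other than $v_a,\dots,v_{a+i-1}$. The subgroup that also avoids the $i$-th color of $I$ is the stabilizer of $\operatorname{span}\{v_a,\dots,v_{a+i-1}\}$. The first $r$ columns of a matrix in $K_{J'}$ range independently over $v_{a+i-1}+F_i$, so $K_{J'}$ is transitive on the flags of complements to $F_1,\dots,F_r$. Hence the part of $Y_{J'}$ with colors in $I$ is $\Opp_r(E)$. Links in $Y_J$ of simplices with no color in $I$ are such complexes $Y_{J'}$. By Steps 1 and 2, $Y_J$ has bounded fillings up to dimension $d$.

\emph{Step 4: cones.} Proceeding simplex by simplex, we obtain a null-homotopy of the $d$-skeleton of $Y_J$ in which the cone over each simplex lies in a subcomplex with at most $s=s(d)$ simplices. So $Y_J$ is $d$-connected. Evaluating a $j$-cochain $\phi$ on the cones gives a coboundary that agrees with $\phi$ on $\tau$, unless the subcomplex of $\tau$ meets the support of $\delta\phi$. For $j=1$ this holds for any group, as we can multiply along paths. Now translate $\phi$ by a uniformly random element of $K_J$. This group is transitive on the simplices with any given colors, so the expected distance to the coboundary is at most $s\binom{l}{j+2}\|\delta\phi\|$.
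\end{proof}

\subsection{A highly connected coset complex}

Let $n\in\{N,M+N\}$ and $r\ge0$. Let $\Gamma_r$ be the group of block matrices over $\OO$
\[
\begin{pmatrix}I_r&\ell&w\\0&g&a\\0&0&1\end{pmatrix},\qquad g\in U<\SL_n(\OO).
\]
Label the first $r$ indices by $o_1,\dots,o_r$ and the last by $*$. For $b<n$, let $e_b^*$ be the $\OO$-linear functional with $e_b^*(e_b)=1$ that vanishes on $e_a$ for $a\not\equiv b\pmod n$. Thus $e^*_{b-n}=te_b^*$. The $\F_p$-spaces
\[
A_c=\operatorname{span}\{e_b:0\le b<c\},\qquad A_c^*=\operatorname{span}\{e_b^*:c\le b<n\}
\]
are $U_c$-invariant. Put $K_0=U_0$. For $0<j<n$, let $K_j$ consist of the matrices with $g\in U_j$, $a\in A_j$, all rows of $\ell$ in $A_j^*$, and $w=0$.

Give the edge $e_{i-1}\to e_i$ the color $i\bmod n$. Then $K_j$ is the pattern group of the line $e_{j-n}\to\dots\to e_{j-1}$. For $j\ne0$ this line has extra edges $*\to e_0$ and $e_{-1}\to o_s$ $(1\le s\le r)$ of color $0$. The subgroup $K_j\cap K_i$ is the one that avoids the color $i$. So the links of non-empty simplices in
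\[
\widetilde X_r=\CC(\Gamma_r,\{K_j\}_{0\le j<n})
\]
are complexes of the form $Y_J$.

\begin{proposition}\label{conn}
The complex $\widetilde X_r$ is $d$-connected.
\end{proposition}
\begin{proof}
Let $r\ge1$, and let $\NN_1\triangleleft\Gamma_r$ consist of the matrices that differ from the identity only in the first row. For an integer $c\le n$, put $j=c\bmod n$ and $q(c)=(j-c)/n$. Define $K(c)$ like $K_j$, except that the first row of $\ell$ ranges over $A_c^*$ and $w_1$ ranges over the polynomials of degree less than $q(c)$. This is a group, because $A_c^*$ takes such values on $A_j$. The groups $K(1),\dots,K(n)$ are the original ones.

For $c=n,n-1,\dots$ in turn, replace $K(c)$ by $K(c-n)$ in the family $K(c),\dots,K(c-n+1)$. We check the hypothesis of Lemma \ref{enlarge}. The group $K(c)\cap\NN_1$ is normal in $K(c-n)$ and lies in every member of the family. In the quotient, the first row is reduced to the coefficients of $e^*_{c-n},\dots,e^*_{c-1}$ and the coefficient of $t^{q(c)}$ in $w_1$; the latter is absent for $c=n$. So the quotient is the pattern group of the line
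\[
e_{j-n}\to\dots\to e_{j-1}\to o_1,
\]
whose last edge has color $j$. For $j\ne0$ the extra edges are $*\to e_0$ and $e_{-1}\to o_s$ $(s\ge2)$. For $j=0$ the only extra edge is $*\to o_1$, and it is absent for $c=n$. For $0\le i<n$, intersecting with $K(c-i)$ keeps $e_b^*$ exactly when $b\ge c-i$, and keeps the coefficient of $t^{q(c)}$ exactly when $i>j$. Thus the intersection is the subgroup that avoids the color $c-i$, and Lemma \ref{links} applies.

In the limit the family becomes $\{K_j\NN_1\}$, whose coset complex is $\widetilde X_{r-1}$. Since $\Delta$ commutes with increasing unions, $\widetilde X_r$ is $d$-connected if $\widetilde X_{r-1}$ is.

For $r=0$, put $K(c)=A_c\rtimes U_c$ and replace $K(c)$ by $K(c+n)$ for $c=0,1,\dots$ in turn. Modulo $A_c$, the new group is the pattern group of the line $*\to e_c\to\dots\to e_{c+n-1}$, whose first edge has color $c$. Its intersection with $K(c+i)$, $0\le i<n$, is the subgroup that avoids the color $c+i$. In the limit we obtain the complex of Theorem \ref{Abr}.
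\end{proof}

\subsection{Robustness and homology of the pieces}

Let $\Aff=\OO^{M+N}\rtimes\SL_{M+N}(\OO)$. For a finitely generated $\OO$-module $W$, let $H(W)$ be the group of block matrices
\begin{equation}\label{HW}
\begin{pmatrix}\xi&\ell&w\\0&g&a\\0&0&1\end{pmatrix},\qquad
\xi\in\langle\zeta\rangle,\ \ g\in\SL_N(\OO),\ \ a\in\OO^N,\ \ \ell\in W^N,\ \ w\in W.
\end{equation}
A \emph{piece} is one of the groups $\Aff$, $H(W)$, $\Z\times H(W)$ and $\F_p\rtimes H(W)$, where $H(W)$ acts on $\F_p$ through $\xi$. In all actions below, the factors $\Z$ and $\F_p$ act trivially.

\begin{proposition}\label{pieces}
Every piece has type $F_{d+1}$, and its transitive actions on sets of size $\asymp\nu_k$ are robust.
\end{proposition}
\begin{proof}
The case $\Z\times H(W)$ follows from that of $H(W)$ by Lemma \ref{normal}. Any other piece $G$ contains some $\Gamma_r$ with finite index. As $\Gamma_r$ is residually finite, it contains a finite index subgroup $\Sigma\triangleleft G$ that contains no non-trivial product of three elements of $\bigcup_jK_j$. Non-trivial elements of $\Sigma$ move every vertex of $\widetilde X_r$ a distance at least $3$. By Proposition \ref{conn}, $\Sigma\backslash\widetilde X_r$ is a model of $\Sigma$, so $\Sigma$ and $G$ have type $F_{d+1}$. By Lemma \ref{normal}, it suffices to treat each of the boundedly many $\Sigma$-orbits $O$. Let $X$ be the corresponding cover. It has $\asymp\nu_k$ vertices and the same links as $\widetilde X_r$.

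The subgroups given by the edges of a single color are elementary Abelian, and any two generate a group of class at most $2$. They generate all the groups $K_J$, and they generate $\Gamma_r$ because $\widetilde X_r$ is connected. By Theorem \ref{EJ} and trickling down, $\Sigma$ has property (T) and $X$ is a $\lambda$-local spectral expander with $\lambda=1/(\sqrt p-n)$. Property (C) now follows from Theorem \ref{DD} and Lemma \ref{links}.

\emph{Property (R).} Write two lifted actions as $\sigma(v,x)=(\sigma v,\alpha(\sigma,v)x)$, and similarly with $\alpha'$. Let $\Sigma$ act on $O\times\Lambda$ by $(v,x)\mapsto(\sigma v,\alpha'(\sigma,v)x\alpha(\sigma,v)^{-1})$. If the lifts of the generators differ over $s$ points, the generators move the indicator of $O\times\{1\}$ by $O(\sqrt s)$ in $\ell^2$. By property (T), it is within $O(\sqrt s)$ of an invariant real function $f$. When $s/\nu_k$ is small, some fibre has exactly one point where $f>1/2$. By transitivity every fibre has exactly one such point $(v,\psi(v))$. The gauge $\psi$ carries $\alpha$ to $\alpha'$, and $|\psi|=O(s)$.

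\emph{Property (S).} Choose a maximal simplex $\sigma$ of $X$ uniformly. Let $\sigma_J$ be its face with colors $J$, and let $E_J$ be the conditional expectation given $\sigma_J$. In each link, the bipartite graph between two colors has second singular value at most $n\lambda$. That is, $\|E_{J\cup a}E_{J\cup b}-E_J\|\le n\lambda$ for distinct $a,b\notin J$. Removing the colors of $I\setminus J$ one at a time gives $\|E_{J\cup a}E_I-E_J\|\le n^2\lambda$ for $J\subseteq I\not\ni a$. Applying this to $E_{J\cup a}E_{J\cup I}E_I$ removes colors from the left factor as well. Hence for all $I,J$,
\begin{equation}\label{swap}
\|E_JE_I-E_{J\cap I}\|\le n^3\lambda .
\end{equation}

Let $\phi$ be a $j$-cocycle, $j\le d$. For $|I|=j+1$, let $f_I$ be the indicator of the event $\phi(\sigma_I)\ne0$, and put $\omega=\sum_I\mathbb E f_I$. As long as it lowers $\omega$, subtract from $\phi$ the coboundary of a cochain supported on the simplices containing one non-empty simplex. There are $O(|\phi|)$ such steps, each of bounded size. It remains to show that at the end $\omega$ is either zero or bounded below.

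Put $F_J=\sum_{I\supseteq J}E_Jf_I$, so that $F_\emptyset=\omega$. Let $\tau$ be a simplex with colors $J$, where $1\le|J|\le j+1$. The cochain $\phi_\tau=\phi(\tau\cup\cdot)$ on its link has minimal norm modulo coboundaries. So $\|\delta\phi_\tau\|\ge\beta\|\phi_\tau\|$, by Lemma \ref{links}, or trivially if $|J|=j+1$. Since $\delta\phi=0$, if $\delta\phi_\tau(\rho)\ne0$ then $\phi$ is non-zero on a face of $\tau\cup\rho$ that does not contain $\tau$. Therefore $F_J\le c_1\sum_{I\not\supseteq J}E_Jf_I$. Here and below the $c_i$ depend only on $d$. By \eqref{swap},
\[
\|F_J\|_2\le c_1\sum_{I\not\supseteq J}\big(\|F_{J\cap I}\|_2+n^3\lambda\sqrt\omega\big).
\]
Induction on $|J|$ gives $\|F_J\|_2\le c_2(\omega+\lambda\sqrt\omega)$. Since $F_J=f_J$ for $|J|=j+1$, we get $\sqrt\omega\le c_3(\omega+\lambda\sqrt\omega)$. As $p$ is large, either $\omega=0$ or $\omega\ge(2c_3)^{-2}$.
\end{proof}

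Every piece is a semidirect product $\NN\rtimes L$. The \emph{Levi part} $L$ is $\SL_{M+N}(\OO)$ for $\Aff$. Otherwise it is the block diagonal subgroup of \eqref{HW}, times $\Z$ if that factor is present. The group $\NN$ is the evident nilpotent normal subgroup.

\begin{lemma}\label{scalar}
Let $G=\NN\rtimes L$ be a piece and let $L\le G_0\le G$. Then $G_0$ is normally generated by $L$, and $H_j(L,\Z)\to H_j(G_0,\Z)$ is an isomorphism for $j\le d$.
\end{lemma}
\begin{proof}
Let $z$ be the central element $\zeta I$ of $L$ for $\Aff$, and $\operatorname{diag}(\zeta^2,\zeta I,1)$ otherwise. The group $\NN_0=G_0\cap\NN$ is a central extension of $\F_p$-vector spaces on which $z$ acts by $\zeta$ and $\zeta^2$. Neither scalar is $1$, which gives the first claim.

The scalar $\zeta$ acts on $H_b(\Z/p,\F_p)$ by $\zeta^{\lceil b/2\rceil}$. By the K\"unneth formula and the spectral sequence of the central extension, the eigenvalues of $z$ on $H_b(\NN_0,\F_p)$, $b\ge1$, are among $\zeta,\dots,\zeta^{2b}$. So $z-1$ is invertible on this space for $1\le b\le d+1$. A central element acts trivially on the homology of $L$ with any coefficients, so $H_*(L,H_b(\NN_0,\F_p))=0$. Over the other prime fields, the locally finite $p$-group $\NN_0$ is acyclic. Thus the split injection $H_j(L)\to H_j(G_0)$ is bijective over every prime field for $j\le d+1$, and hence over $\Z$ for $j\le d$.
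\end{proof}

\section{A finitely presented ring of operators}

Write the monomials of $\OO_k$ in base $k$, as $(a,b)=t^{a+kb}$ with $0\le a,b<k$. Put $(a,b)=0$ if an index is out of range. Besides multiplication by $t$, consider the following $\F_p$-linear operators on $\OO_k$:
\begin{align*}
u(a,b)&=(a+1,b), & v(a,b)&=(a,b+1), & v^*(a,b)&=(a,b-1),\\
\tau(a,b)&=(b,a), & \pi(a,b)&=\mathbf 1_{a=0}\,(0,b), & \kappa(a,b)&=\mathbf 1_{a=k-1}\,(0,b),\\
\gamma(a,b)&=\mathbf 1_{a=b}\,(a,0), & \ep(a,b)&=\mathbf 1_{a=b=0}\,(0,0),
\end{align*}
and the operator $t^*$ that sends $1$ to $0$ and $t^j$ to $t^{j-1}$ for $0<j<k^2$. Evaluating on monomials shows that for every $k$:
\begin{gather*}
u\text{ and }\pi\text{ commute with }v\text{ and }v^*,\qquad \kappa v=v\kappa,\qquad \tau u=v\tau,\qquad \tau^2=1,\\
\gamma uv=u\gamma,\qquad \gamma u=u\gamma v^*,\qquad \gamma\pi=\ep,\qquad \kappa\tau\pi=\ep\kappa\tau\pi,\\
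\ep^2=\pi\ep=\gamma\ep=\tau\ep=\ep,\qquad t=u+v\kappa,\qquad tt^*=1-\ep .
\end{gather*}
Let $R$ be the $\F_p$-algebra with these ten generators and these relations. It does not depend on $k$, and it acts on every $\OO_k$. In particular it contains $\OO$. The last relation gives, for every $s$,
\begin{equation}\label{unit}
1=t^s(t^*)^s+\sum_{j<s}t^j\ep(t^*)^j .
\end{equation}

\begin{lemma}\label{ring}
Let $J_k$ be the left ideal of $R$ generated by $1-\ep$ and by all the elements $\ep r$ that annihilate $1\in\OO_k$. Then $t^{k^2}\in J_k$.
\end{lemma}
\begin{proof}
Let $e$ be the class of $1$ in $R/J_k$. There is an $R$-linear map $R/J_k\to\OO_k$ with $e\mapsto1$. We have $\ep e=e$, and hence $\pi e=\gamma e=\tau e=e$. If $\ep r\cdot1=c\in\F_p$ in $\OO_k$, then $\ep(r-c)\in J_k$, so $\ep re=ce$. Since $v^k=0$ on $\OO_k$, we obtain
\[
u^ke=u^k\gamma e=\gamma u^kv^ke=u^k\gamma(v^*)^kv^ke=u^k\gamma\pi(v^*)^kv^ke=u^k\ep(v^*)^kv^ke=0 .
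\]
Applying $\tau$ gives $v^ke=0$. Thus the span $S$ of the vectors $u^av^be$, $0\le a,b<k$, is invariant under $u$ and $v$. Also $u^ae=\tau\pi v^ae$, so $\kappa u^ae=\ep\kappa u^ae\in\F_pe$. As $\kappa$ commutes with $v$, the space $S$ is invariant under $\kappa$, and therefore under $t$. It has dimension at most $k^2$ and maps onto $\OO_k$, so it is isomorphic to $\OO_k$ as an $\OO$-module. Hence $t^{k^2}e=0$.
\end{proof}

\section{Simply connected robust complexes}

\subsection{A graph of groups acting on $V_k$}

The group $\Aff$ acts on $V_k$, whose points we write as $(x,y)\in\OO_k^M\times\OO_k^N$. If $W$ is a finitely generated right $\OO$-submodule of $R^M$, then the element \eqref{HW} of $H(W)$ acts by
\[
(x,y)\mapsto(\xi x+\ell y+w\cdot1,\ gy+a).
\]
The orbit of $0$ is $(W\cdot1)\times\OO_k^N$. This is all of $V_k$ when $W$ contains $W_0=\OO^M$. Since $N$ divides $M$, the group $H_0=H(W_0)$ is a subgroup of $\Aff$. Each $h\in\St_M(R)$ defines an isomorphism $H(W)\to H(hW)$ by $(\ell,w)\mapsto(h\ell,hw)$.

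Let $\Omega$ consist of $1$ and the ten generators of $R$. By Theorem \ref{KM}, $\St_M(R)$ has a finite presentation on the generators $x_{ij}(r)$, $r\in\Omega$. Fix a finitely generated $W\supseteq W_0$ that contains $hW_0$ whenever $h$ is a generator or a terminal segment of a relator.

Form the amalgam $\Aff*_{H_0}H(W)$. For each generator $h$, add a stable letter $s_h$ that induces the above isomorphism $H(W\cap h^{-1}W)\to H(hW\cap W)$. Call the resulting group $G^+$. It acts on $V_k$, with $s_h(x,y)=(hx,y)$.

To glue two copies of $G^+$, write $x=(z,y')$, where $z$ is a column of length $N$ and $y'$ is an $N\times N$ matrix. Let $P=H(\OO^N)$, and let its element \eqref{HW} act on $\OO^{M+N}$ by
\[
\iota^+:\ (z,y',y)\mapsto\big(\xi z+\ell y+w,\ (\xi y'+\ell)g^{-1},\ gy+a\big).
\]
This is the action of $P$ on the cosets of its Levi part. It embeds $P$ in $\Aff$, and it is transitive on $V_k$. Conjugating it by the quadratic bijection $\theta(z,y',y)=(z-y'y,y',y)$ gives
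\[
\iota^-=\theta\iota^+\theta^{-1}:\ (z,y',y)\mapsto\big(\xi z+w-(\xi y'+\ell)g^{-1}a,\ (\xi y'+\ell)g^{-1},\ gy+a\big).
\]
The point is that $\iota^-$ is again an embedding of $P$ in $\Aff$. Let $G^-$ be a copy of $G^+$, and let $f\in G^-$ act on $V_k$ by $\theta^{-1}f\theta$. Then
\[
G=G^+*_PG^-,
\]
amalgamated via $\iota^+$ and $\iota^-$, acts on $V_k$. It is the fundamental group of a finite graph of groups that does not depend on $k$. All vertex and edge groups are pieces that act transitively on $V_k$. Their Levi parts and the stable letters fix $0$.

\subsection{The complexes}

In each of $G^+$ and $G^-$, consider the following finitely many elements $\rho$, each with a subgroup $H_\rho$. We write $b_1,\dots,b_M$ for the standard basis of $R^M$.
\begin{enumerate}
\item The relators of $\St_M(R)$, written in the letters $s_h$, with $H_\rho=H_0$.
\item The elements $s_h\bar h^{-1}$, where $h$ is $x_{ij}(1)$ or $x_{ij}(t)$ and $\bar h\in\Aff$ is the corresponding elementary matrix, with $H_\rho=H_0$.
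\item The translation by $w=b_1(1-\ep)$ in $H(W)$, with $H_\rho=H_0$.
\item The letter $s_h$ for $h=x_{12}(\ep)$, with $H_\rho=H(W')$, where $W'=\{w\in W:\ep w_2=0\}$.
\end{enumerate}
Let $V_\rho$ be the $H_\rho$-orbit of $0$. In the first three cases $V_\rho=V_k$. In the fourth case $W'$ contains $b_2(1-\ep)$ and all $b_i$ with $i\ne2$. So $V_\rho$ is the set $\{\ep x_2=0\}$, or its preimage under $\theta$, and it has size $\nu_k/p$. In all cases $\rho$ fixes $V_\rho$ pointwise.

In cases 1, 2 and 4, the element $\rho$ centralizes $H_\rho$; in case 1 this is ensured by the choice of $W$. Put $\widehat H_\rho=\Z\times H_\rho$ in these cases. In case 3, $\rho$ has order $p$ and $H_\rho$ acts on $\langle\rho\rangle$ through $\xi$; put $\widehat H_\rho=\F_p\rtimes H_\rho$. We obtain homomorphisms
\[
G\longleftarrow\widehat H_\rho\longrightarrow H_\rho,
\]
which send the generator of the new factor to $\rho$ and to $1$, respectively.

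Choose models of dimension at most $d+1$ for all the pieces involved. Any homomorphism from a piece to a group with a model is then induced by a PL map of models. The graph of groups gives a graph of spaces $\BB_0$. Its universal cover is a tree of $d$-connected spaces, so $\BB_0$ is a model of $G$. After adding mapping cylinders, we may assume that the $B\widehat H_\rho$ are disjoint subcomplexes of $\BB_0$. Let $\BB$ be obtained from $\BB_0$ by attaching the mapping cylinders of the maps $B\widehat H_\rho\to BH_\rho$. Triangulate $\BB$ so that all these parts are subcomplexes. It does not depend on $k$.

Define $Z_k$ as follows. Start with the cover of $\BB_0$ corresponding to $V_k$. For each $\rho$, attach the cover of the mapping cylinder corresponding to $V_\rho$, along the component of the preimage of $B\widehat H_\rho$ that corresponds to $V_\rho$. The projection $Z_k\to\BB$ is injective on every vertex star. So $(Z_k)$ has bounded degree and $\asymp\nu_k$ vertices.

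\begin{theorem}\label{Z}
The family $(Z_k)$ is robust. The complexes $Z_k$ and $\BB$ are simply connected, and the map $Z_k\to\BB$ is $d$-connected.
\end{theorem}
\begin{proof}
Cut the cylinders of the graph of spaces in the usual way. Then $Z_k$ is built by finitely many gluings, in which the basic parts and the intersections are disjoint unions of connected covers of models of pieces, of degree $\asymp\nu_k$. Proposition \ref{pieces} and Lemma \ref{glue} show that $(Z_k)$ is robust. In each piece the stabilizer of $0$ contains the Levi part. By Lemma \ref{scalar}, each of these covering maps is an isomorphism on integral homology up to degree $d$. By the Mayer--Vietoris sequence, the relative homology of $Z_k\to\BB$ vanishes up to degree $d$. By the relative Hurewicz theorem, it remains to prove simple connectivity.

Let $G_0<G$ be the stabilizer of $0$. By van Kampen's theorem, $\pi_1(Z_k)=G_0/Q$, where $Q$ is the normal closure in $G_0$ of the elements $\rho$. Since $H_\rho$ normalizes $\langle\rho\rangle$ and is transitive on $V_\rho$,
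\begin{equation}\label{conj}
f^{-1}\rho f\in Q\qquad\text{whenever } f\in G \text{ and } f\cdot0\in V_\rho .
\end{equation}
In particular, $Q$ contains the normal closure $Q_0$ in $G$ of the elements of types 1--3. We work modulo $Q_0$.

\emph{Step 1: translations.} Fix one of the copies $G^\pm$. The relators of type 1 give a homomorphism $\St_M(R)\to G_0/Q_0$. The translations $T_i\in H_0$ by $b_i$ satisfy the hypotheses of Lemma \ref{affine}. So the homomorphism extends to $R^M\rtimes\St_M(R)\to G/Q_0$, compatibly with the action on $V_k$. Write $T_i(r)$ for the image of $b_ir$. By the relators of type 2, for $r\in\OO$ the images of $x_{ij}(r)$ and $b_ir$ are the corresponding elements of $\Aff$.

Since $\St_M(R)$ normalizes $Q$, the set $J=\{r\in R:T_1(r)\in Q\}$ is a left ideal. It contains $1-\ep$ by type 3. Suppose that $\ep r\cdot1=0$ in $\OO_k$. Then $T_2(r)$ moves $0$ into the set $V_\rho$ of type 4, and \eqref{conj} gives
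\[
T_1(\ep r)=\big(T_2(r)^{-1}x_{12}(\ep)T_2(r)\big)\,x_{12}(\ep)^{-1}\in Q .
\]
Thus $J\supseteq J_k$, and $t^{k^2}\in J$ by Lemma \ref{ring}. Conjugating by $\SL_{M+N}(\OO)<G_0$, we find that in both copies of $\Aff$ all the translations by $t^{k^2}\OO^{M+N}$ lie in $Q$.

\emph{Step 2: the second copy.} Take the element of $P$ that differs from the identity only in $a=t^{k^2}e_0$. Under $\iota^+$ it is a translation, so it lies in $Q$. Under $\iota^-$ it is the same translation composed with the linear map $z\mapsto z-t^{k^2}y'e_0$. Hence this linear map, as an element of $G^-$, lies in $Q$. Its commutator with the elementary matrix that adds one coordinate of $z$ to another is an elementary matrix with entry $\pm t^{k^2}$. By conjugation, all $x_{ij}(t^{k^2})$ of the copy $G^-$ lie in $Q$.

By the Steinberg relations, $\{r\in R:x_{12}(r)\in Q\}$ is a two-sided ideal. It contains $t^{k^2}$, and it contains $\ep$ by type 4. By \eqref{unit} it contains $1$. The element $x_{12}(1)$ normally generates both $\St_M(R)$ and $\SL_{M+N}(\OO)$. So in $G^-$, the stable letters and $\SL_{M+N}(\OO)$ lie in $Q$.

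\emph{Step 3: the first copy.} By Step 2 the Levi part of $P$ lies in $Q$. Its image under $\iota^+$ contains a non-central element of $\SL_{M+N}(\F_p)$, and such an element normally generates $\SL_{M+N}(\F_p)$. So $x_{12}(1)\in Q$ in $G^+$ as well. As before, the stable letters and $\SL_{M+N}(\OO)$ lie in $Q$.

All vertex and edge groups are transitive on $V_k$. Therefore $G_0$ is generated by the stable letters and the stabilizers of $0$ in the vertex groups. By Lemma \ref{scalar}, each of these stabilizers is normally generated by its Levi part, which lies in a copy of $\SL_{M+N}(\OO)$. Hence $Q=G_0$, and $Z_k$ is simply connected. The same lemma shows that $G_0$ normally generates $G$. So $\pi_1(\BB)$, the quotient of $G$ by all the $\rho$, is trivial too.
\end{proof}

\section{Coboundary expansion in all degrees}

Say that a family \emph{expands} in degree $j$ over a class of groups if every $j$-cochain $\phi$ with such coefficients differs from a coboundary on $O(|\delta\phi|)$ simplices.

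\begin{lemma}\label{expand}
A family with $O(\nu_k)$ simplices that satisfies {\rm(S)} and is $j$-connected, where $j<d$, expands in degree $j$ over all Abelian groups.
\end{lemma}
\begin{proof}
If $|\delta\phi|>\eta\nu_k$ there is nothing to prove. Otherwise $\delta\phi=\delta\psi$ with $|\psi|=O(|\delta\phi|)$. Then $\phi-\psi$ is a cocycle, hence a coboundary.
\end{proof}

By Theorem \ref{Z}, the family $(Z_k)$ therefore expands in degree $0$. By (C) and simple connectivity, it expands in degree $1$ over all groups. We now remove its higher homotopy groups.

Let $\mathcal E\to\BB$ be the path fibration, and let $\mathcal E_\sigma$ be the preimage of a closed simplex $\sigma$. Since $\BB$ is finite and simply connected, $\mathcal E_\sigma\simeq\Omega\BB$ is connected and has the homotopy type of a complex with finite skeleta. Its fundamental group is the Abelian group $\Pi=\pi_2(\BB)$.

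By induction on $\dim\sigma$, choose finite simplicial complexes $E_\sigma\supseteq E_{\partial\sigma}=\bigcup_{\sigma'\subsetneq\sigma}E_{\sigma'}$ with compatible $(d+2)$-connected maps $E_\sigma\to\mathcal E_\sigma$. To do so, factor the given map $E_{\partial\sigma}\to\mathcal E_\sigma$ up to homotopy through a large finite skeleton, and take the mapping cylinder. Multiply all the $E_\sigma$ by a $d$-simplex, triangulate compatibly, and subdivide barycentrically.

For every simplex $\tau$ of $Z_k$, lying over $\sigma$, take a copy $Z'_\tau$ of $E_\sigma$. Glue these copies along the inclusions given by the face relation. The result $Z'_k$ is a simplicial complex of bounded degree with $\asymp\nu_k$ vertices, and each of its simplices of dimension less than $d$ lies in a $d$-simplex.

\begin{proposition}\label{fibre}
The complexes $Z_k'$ are $(d-1)$-connected and satisfy {\rm(S)}.
\end{proposition}
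\begin{proof}
The natural map $Z'_k\to Z_k\times_\BB\mathcal E$ is $(d+2)$-connected over each simplex, so it is $(d+2)$-connected. Its target is the homotopy fibre of $Z_k\to\BB$, which is $(d-1)$-connected by Theorem \ref{Z}.

Fix a test sequence, and filter the test complex of $(Z'_k)$ by the skeleta of $\BB$. For a simplex $\sigma$ of $\BB$, let $\mathcal M_\sigma(A_i)$ be the group of sequences of $A_i$-valued functions on the simplices of $Z_{k_i}$ over $\sigma$, with support $O(s_i)$, modulo the eventually zero ones. This is an exact functor of the sequence $(A_i)$. Hence the spectral sequence of the filtration has
\[
E_1^{a,b}=\bigoplus_{\dim\sigma=a}\mathcal M_\sigma\big(H^{a+b}(E_\sigma,E_{\partial\sigma};A_i)\big).
\]
For $a+b\le d+1$, we have $H^{a+b}(E_\sigma,E_{\partial\sigma};A_i)=H^b(\Omega\BB,A_i)$. As $\BB$ is simply connected, in this range the row $E_1^{*,b}$ is the test complex of $(Z_k)$ with the coefficient groups $H^b(\Omega\BB,A_i)$, exactly as in the Serre spectral sequence. Since $(Z_k)$ satisfies (S), $E_2^{a,b}=0$ for $a+b\le d$.
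\end{proof}

\begin{proposition}\label{nonab}
The family $(Z'_k)$ expands in degree $1$ over all groups.
\end{proposition}
\begin{proof}
Let $\phi$ be a $\Lambda$-valued $1$-cochain and put $s=|\delta\phi|$. The fundamental groups of the $Z'_\tau$ are identified with $\Pi$, compatibly with inclusions. For all but $O(s)$ simplices $\tau$ of $Z_k$, the restriction of $\phi$ to $Z'_\tau$ is a cocycle. Its monodromy is a conjugacy class of homomorphisms $\Pi\to\Lambda$, the same for $\tau$ and for its faces. Since $(Z_k)$ expands in degree $0$, a single class $[\chi]$ occurs on a subcomplex $Z^\circ\subseteq Z_k$ that misses only $O(s)$ simplices. Let $A=\chi(\Pi)$, and let $\Lambda'\supseteq A$ be its centralizer.

For $\tau\in Z^\circ$, consider the gauges on $Z'_\tau$ that make $\phi$ an $A$-valued cocycle with monodromy $\chi$, modulo $A$-valued gauges. They form a torsor under $\Lambda'/A$, and restriction to a face of $\tau$ is an isomorphism of torsors. Choosing a point in the torsor of each vertex gives a $\Lambda'/A$-valued cocycle on $Z^\circ$. Extend it by $1$ to $Z_k$; its coboundary has support $O(s)$. Since $(Z_k)$ expands in degree $1$ over all groups, the points can be chosen compatibly on a subcomplex that misses only $O(s)$ simplices.

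These choices give a gauge $\psi$ on $Z'_k$ such that $\psi.\phi$ is $A$-valued outside $O(s)$ edges. Replace the remaining values by $1$. We obtain an $A$-valued cochain whose coboundary has support $O(s)$. By Proposition \ref{fibre} and Lemma \ref{expand}, it differs from a coboundary on $O(s)$ edges. Hence so does $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X_k$ be the $d$-skeleton of $Z'_k$. It is pure, it has bounded degree, and it has $\asymp\nu_k$ vertices. By Proposition \ref{fibre} it is $(d-1)$-connected. The cochains of $X_k$ and $Z'_k$ coincide up to degree $d$. So $(X_k)$ expands in every degree below $d$ over all Abelian groups, by Proposition \ref{fibre} and Lemma \ref{expand}. In degree $0$ this covers all groups, and in degree $1$ all groups are covered by Proposition \ref{nonab}. Finally, $\|\phi\|\asymp|\phi|/\nu_k$ on $X_k$, which gives a constant $\beta>0$ independent of $k$ and of the coefficients.
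\end{proof}

\end{document}
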